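\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\DeclareMathOperator{\Ad}{Ad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\davg}{\delta_{\mathrm{avg}}}
\newcommand{\drnd}{\delta_{\mathrm{rnd}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Areas of random loops in finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the averaged Dehn function is strictly smaller than the Dehn function in every non-hyperbolic group with subexponential Dehn function, which confirms a prediction of Gromov. In the other direction, we show that in an amenable group, fillings of random loops yield fillings of arbitrary loops. A random loop of length $n$ has area of order $n^{\alpha/2}$ in every nilpotent group with Dehn function $n^\alpha$, $\alpha>2$, and the logarithm of its area has order $n^{1/3}$ in every polycyclic group with exponential Dehn function.
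\end{abstract}
\keywords{random walk bridge, averaged Dehn function, nilpotent group, polycyclic group}
\subjclass[2020]{20F65; 60B15}

\maketitle

\section{Introduction}

The Dehn function $\delta(n)$ of a finitely presented group is the largest filling area of a loop of length at most $n$ (see \cite{Bri}). Gromov \cite[5.A$'_6$]{Gr} asked what happens when the worst loop is replaced by a random one, and predicted that in many cases the area should become asymptotically smaller. In this paper, we will compare the two problems. Our random loop $W$ is a lazy symmetric random walk conditioned to be back at the identity at time $n$. We write $\pp_n$ for its law and $\delta(W)$ for its area. The \emph{averaged Dehn function} is $\davg(n)=\E_n[\delta(W)]$.

Gromov's prediction was verified for abelian groups by Kukina and Roman'kov \cite{KR} and Bogopolski and Ventura \cite{BV}, and for nilpotent groups by Roman'kov \cite{Ro} and Young \cite{Yo}. Young showed that in a nilpotent group,
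\begin{equation}\label{eq:young}
\delta(n)=O(n^\alpha)\quad\Longrightarrow\quad \davg(n)=O(n^{\alpha/2})\qquad(\alpha>2),
\end{equation}
with an extra factor $\ln n$ when $\alpha=2$. He asked how far this extends, since the proof needs two-sided heat kernel estimates. More recently, Garc\'{\i}a-Mej\'{\i}a and Goldsborough \cite{GG} treated acylindrically hyperbolic groups with polynomial Dehn function, for a different model of random filling.

Lower bounds have come from abelian invariants of the loop. Schapira and Young \cite{SY} used winding numbers to show that $\davg(n)\ge cn\ln\ln n$ in $\Z^2$. Young used central extensions to show that \eqref{eq:young} is sharp when such an extension detects the Dehn function. This need not happen \cite{We}: there is a nilpotent group with Dehn function $n^4$ in which central extensions detect only $n^3$ \cite{LPT}.

We will first prove Gromov's prediction with no assumption on the structure of the group. Here $\preceq$ is the usual ordering of Dehn functions, recalled in Sec.~\ref{sec:prelims}. All four theorems below hold for every finite presentation and every lazy symmetric walk on its generators.

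\begin{thm}\label{thm:gromov}
Let $G$ be a finitely presented group with $\delta(n)\le e^{o(n)}$. Then $\delta\preceq\davg$ if and only if $G$ is hyperbolic. If $\delta(n)=O(n^\alpha)$ for some $\alpha>1$, then $\davg(n)=o(n^\alpha)$.
\end{thm}

The growth hypothesis cannot be removed; see Sec.~\ref{sec:ext}.

Next, we will show that \eqref{eq:young} can always be reversed. Call $f:[1,\infty)\to(0,\infty)$ \emph{regular} if there are $2<a\le a'$ such that $f(r)/r^a$ is non-decreasing and $f(r)/r^{a'}$ is non-increasing. An example is $r^\alpha(1+\ln r)^\beta$ with $\alpha>2$ and $\beta\ge0$.

\begin{thm}\label{thm:nil}
Let $G$ be a finitely generated virtually nilpotent group which is not virtually cyclic. Then
\begin{equation}\label{eq:exponent}
\limsup_{n\to\infty}\frac{\ln\davg(n)}{\ln n}=\frac12\limsup_{n\to\infty}\frac{\ln\delta(n)}{\ln n}.
\end{equation}
If $f$ is regular, then $\delta(n)\asymp f(n)$ if and only if $\davg(n)\asymp f(\sqrt n)$. In that case, for every $\epsilon>0$ there is a $C$ such that for all sufficiently large $n$,
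$$\pp_n\bigl[C^{-1}f(\sqrt n)\le\delta(W)\le Cf(\sqrt n)\bigr]\ge1-\epsilon.$$
\end{thm}

In particular, for these groups the growth exponent of $\davg$ is independent of the walk and is a quasi-isometry invariant. The question of invariance is raised in \cite{Yo,SY}.

Random loops control arbitrary loops in other amenable groups too. Let $p_n(1)$ be the return probability of the walk and let $\Phi(n)=1-\ln p_n(1)$. By Kesten's theorem \cite{Ke}, $n/\Phi(n)\to\infty$ exactly when $G$ is amenable.

\begin{thm}\label{thm:amen}
Let $G$ be finitely presented. For every integer $k\ge1$ and every $\epsilon>0$, there is a $c>0$ with the following property. Let $1\le\ell\le c\sqrt{n/\Phi(n)}$, and let $w_0,\dots,w_k$ be words of length at most $\ell$ representing the identity, with $\delta(w_i^{-1}w_j)\ge M$ for all $i\ne j$. Then
$$\pp_n\Bigl[\delta(W)<\frac{M}{4\ell}\Bigr]\le\frac1{k+1}+\epsilon.$$
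\end{thm}

Taking $k=1$, $\epsilon=1/4$ and $w_0$ empty gives $\davg(n)\ge\delta(\ell)/16\ell$ in this range of $\ell$. The range is sharp for a large class of solvable groups.

\begin{thm}\label{thm:poly}
Let $G$ be a polycyclic group with exponential Dehn function, or a Baumslag--Solitar group $BS(1,q)$ with $q\ge2$. For every $\epsilon>0$ there is a $C$ such that for all sufficiently large $n$,
$$\pp_n\bigl[C^{-1}n^{1/3}\le\ln\delta(W)\le Cn^{1/3}\bigr]\ge1-\epsilon.$$
\end{thm}

By a theorem of Cornulier and Tessera \cite{CT}, this covers every polycyclic group whose Dehn function is not polynomially bounded. Young \cite{Yo} suggested that random loops in $BS(1,q)$ should have subexponential area. The theorem shows that this is true of typical loops, though for large $q$ it is false of the mean.

The idea behind Theorem~\ref{thm:gromov} is that a random loop has sublinear diameter in every group. This follows from Carne's method \cite{Ca}, once the Markov operator is divided by its spectral radius. For the lower bounds, we do not look for an invariant which detects area. We assume that random loops have small fillings and use them to fill a given loop, in the spirit of random self-reduction in complexity theory \cite{BLR}. In a nilpotent group, we tile the given loop by random loops of all sizes. In a general amenable group, we attach a short list of paths to each point and transport these lists around the loop.

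Sec.~\ref{sec:prelims} contains notation and known results. Theorems~\ref{thm:gromov}, \ref{thm:nil} and \ref{thm:amen} are proved in Secs.~\ref{sec:gromov}, \ref{sec:nil} and \ref{sec:amen}, and in Sec.~\ref{sec:poly} we apply the last of these to prove Theorem~\ref{thm:poly}. Sec.~\ref{sec:ext} extends \eqref{eq:young}, up to logarithms, to groups with the rapid decay property, and discusses Sapir's random Dehn function.

\section{Preliminaries and notation}\label{sec:prelims}

We write $f\asymp g$ if $f/g$ stays between two positive constants for large $n$. We write $f\preceq g$ if there is an integer $C$ with $f(n)\le Cg(Cn+C)+Cn+C$ for all $n$. The letters $c$ and $C$ denote positive constants which may change from line to line.

Fix a finite presentation of $G$. Let $F$ be the free group on its generators and $u\mapsto\bar u$ the map $F\to G$. Let $S\subset F$ consist of the generators, their inverses and $1$. Words are words in $S$, and we also regard them as elements of $F$. The word metric on $G$ is $d$, and $|x|=d(1,x)$. A word $w$ is \emph{null} if $\bar w=1$. Its area $\delta(w)$ is then the least number of conjugates of relators and their inverses with product $w$. For null words $w,w'$ and $u\in F$,
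\begin{equation}\label{eq:norm}
\delta(ww')\le\delta(w)+\delta(w'),\qquad\delta(w^{-1})=\delta(uwu^{-1})=\delta(w).
\end{equation}
Thus if a disc is tiled by polygons labelled by null words, the area of its boundary word is at most the sum of their areas. For real $r\ge0$, $\delta(r)$ is the largest area of a null word of length at most $r$. Hyperbolic groups have $\delta(n)=O(n)$, and every group with $\delta(n)=o(n^2)$ is hyperbolic (Gromov; see \cite{Bo}). Virtually nilpotent groups have polynomially bounded Dehn functions (see \cite{GHR}).

Let $\mu$ be a symmetric probability measure with support $S$. For a word $u$, let $\mu(u)$ be the product of the masses of its letters. Under $\pp$, the letters $s_1,s_2,\dots$ are independent with law $\mu$. Set
$$W_t=s_1\cdots s_t,\qquad X_t=\overline{W_t},\qquad p_t(x)=\pp[X_t=x]=p_t(x^{-1}).$$
Let $\pp_n=\pp[\,\cdot\mid X_n=1]$, and under $\pp_n$ write $W=W_n$. The law of $W$ is invariant under cyclic permutation of the letters, so $d(X_t,X_{t'})$ has the law of $|X_{t'-t}|$ for $t<t'$. A \emph{bridge} of length $t$ from $x$ to $y$ is a copy of $W_t$ conditioned on $X_t=x^{-1}y$. Its inverse is a bridge from $y$ to $x$.

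We will use two known estimates for $p_t$.

\begin{thm}[\cite{HSC}]\label{thm:hsc}
Suppose that balls of radius $r$ in $G$ have volume $\asymp r^D$, as they do when $G$ is virtually nilpotent. There is a $C_0$ such that for all $t\ge1$,
\begin{align*}
p_t(x)&\le C_0\,t^{-D/2}e^{-|x|^2/C_0t}&&\text{for all }x,\\
p_t(x)&\ge C_0^{-1}t^{-D/2}e^{-C_0|x|^2/t}&&\text{if }|x|\le t/C_0.
\end{align*}
\end{thm}

\begin{thm}[\cite{Al,PSC}]\label{thm:alex}
If $G$ is polycyclic or $G=BS(1,q)$, then $\Phi(n)=O(n^{1/3})$.
\end{thm}

Last, we recall the dyadic filling of \cite{Yo}. Let $n\ge2$, $I=\lceil\log_2n\rceil$ and $t_{i,l}=\lfloor ln/2^i\rfloor$. For $0\le i<I$ and $0\le l<2^i$, let $L_{i,l}$ be $2$ plus the perimeter of the triangle with vertices $X_{t_{i,l}}$, $X_{t_{i+1,2l+1}}$, $X_{t_{i,l+1}}$. These three times differ by at most $2n/2^i$. Join consecutive points of level $i$ by geodesics if $i<I$, and by subwords of $W$, which have at most one letter, if $i=I$. The resulting triangles tile $W$, so
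\begin{equation}\label{eq:dyadic}
\delta(W)\le\sum_{i<I}\sum_{l<2^i}\delta(L_{i,l}).
\end{equation}

\section{Proof of Theorem \ref{thm:gromov}}\label{sec:gromov}

Let $P$ be the Markov operator of the walk on $\ell^2(G)$, let $\rho=\|P\|$, and let
$$\Psi(n)=\ln\bigl(\rho^n/p_n(1)\bigr)\ge0.$$
Since the walk is symmetric and lazy, $p_n(1)^{1/n}\to\rho$. Thus $\Psi(n)=o(n)$ in every group.

\begin{prop}\label{prop:diam}
For all $n\ge1$ and $\lambda>0$, with $\pp_n$-probability at least $1-2n^2e^{-\lambda}$,
$$d(X_t,X_{t'})^2\le2(t'-t)(\Psi(n)+\lambda)\quad\text{for all }0\le t<t'\le n.$$
\end{prop}
\begin{proof}
Let $T_j$ be the Chebyshev polynomials and let $Y_t$ be a simple random walk on $\Z$. As in \cite{Ca}, we use the identity $z^t=\E[T_{|Y_t|}(z)]$. Applied to $P/\rho$, it gives
$$p_t=\rho^t\,\E\bigl[T_{|Y_t|}(P/\rho)\,p_0\bigr].$$
The operator $P/\rho$ is self-adjoint with spectrum in $[-1,1]$, so $T_j(P/\rho)p_0$ has norm at most $1$. It is supported in the ball of radius $j$. Hence
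$$\|p_t1_{\{|x|\ge r\}}\|_2\le\rho^t\,\pp[|Y_t|\ge r]\le2\rho^te^{-r^2/2t}.$$
Since $\|p_{n-t}\|_2\le\rho^{n-t}$, the Cauchy--Schwarz inequality gives
$$\pp_n[|X_t|\ge r]=\sum_{|x|\ge r}\frac{p_t(x)p_{n-t}(x)}{p_n(1)}\le2e^{\Psi(n)-r^2/2t}.$$
The proposition follows from cyclic invariance and a union bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gromov}]
Fix an integer $m\ge1$ and let $\lambda=n/4m^2$. For large $n$ we have $\Psi(n)\le\lambda$, so on the event of Proposition~\ref{prop:diam}, $|X_t|\le n/m$ for all $t$. Cut $W$ into $m$ arcs of length at most $\lceil n/m\rceil$ and join their endpoints to $1$ by geodesics. This tiles $W$ by $m$ loops of length at most $4n/m$. Since $\delta(n)\le e^{o(n)}$, for all sufficiently large $n$,
\begin{equation}\label{eq:cut}
\davg(n)\le m\,\delta(4n/m)+2n^2e^{-n/4m^2}\delta(n)\le m\,\delta(4n/m)+1.
\end{equation}
If $\delta(n)=O(n^\alpha)$, this gives $\limsup\davg(n)/n^\alpha\le Cm^{1-\alpha}$ for every $m$, which proves the second statement.

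If $G$ is hyperbolic, then $\delta(n)=O(n)$, so $\delta\preceq\davg$. Conversely, suppose that $\delta(n)\le K\davg(Kn+K)+Kn+K$ for some integer $K$. By \eqref{eq:cut}, for each $m$ and all sufficiently large $n$,
$$\delta(n)\le Km\,\delta(8Kn/m)+3Kn.$$
Choose $m$ so that $Km(8K/m)^{3/2}\le1/2$. Induction on $n$ then gives $\delta(n)=O(n^{3/2})$, so $G$ is hyperbolic.
\end{proof}

\section{Proof of Theorem \ref{thm:nil}}\label{sec:nil}

In this section, $G$ is as in Theorem~\ref{thm:nil}, $D$ is its degree of growth, and $f$ is regular with exponents $a,a'$. By Theorem~\ref{thm:hsc},
\begin{equation}\label{eq:density}
p_{n-t}(x)\le Cp_n(1)\quad\text{for all }x\in G\text{ and }t\le n/2.
\end{equation}
So for $t\le n/2$, the law of $W_t$ under $\pp_n$ has density at most $C$ with respect to its law under $\pp$.

\subsection{Sketch of proof}

Inequality \eqref{eq:dyadic} fills a random loop with geodesic triangles. We will exchange the two roles, and fill an arbitrary loop with polygons whose sides are bridges. A polygon with prescribed corners is far from being a random loop. However, if each corner is spread over a ball of about the size of the polygon, its law has bounded density with respect to that of a random loop. This leads to the following bound.

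\begin{prop}\label{prop:tile}
There are an integer $b$ and a constant $C$ such that for all $J\ge2$ and all integers $n_j\ge8b\,4^j$, $0\le j<J$,
$$\delta(2^J)\le C2^J+C\sum_{j=0}^{J-1}2^{J-j}\Bigl(\frac{n_j}{4^j}\Bigr)^{D/2}\davg(n_j).$$
\end{prop}

The freedom in the choice of $n_j$ lets us bound $\davg(n)$ from below at every $n$. To pass from the mean to a typical loop, we will resample the loop at many scales and prove:

\begin{prop}\label{prop:small}
Suppose that $\E_n[\delta(W)]\asymp f(\sqrt n)$ and $\E_n[\delta(W)^2]=O(f(\sqrt n)^2)$. For every $\epsilon>0$ there is a $c>0$ such that $\pp_n[\delta(W)<cf(\sqrt n)]\le\epsilon$ for all sufficiently large $n$.
\end{prop}

We first deduce the theorem from these two propositions.

\begin{proof}[Proof of Theorem \ref{thm:nil}]
Write $\|\cdot\|_q$ for the norm in $L^q(\pp_n)$. By \eqref{eq:density} and Theorem~\ref{thm:hsc}, $\E_n[|X_t|^q]\le C_qt^{q/2}$ for $t\le n/2$. The same holds for $t>n/2$, since $|X_t|$ has the law of $|X_{n-t}|$. So $\|L_{i,l}\|_q\le C_qr_i$, where $r_i=\sqrt{n/2^i}$. If $\delta=O(f)$, then $\delta(L_{i,l})\le Cf(r_i)(1+L_{i,l}/r_i)^{a'}$. Together with \eqref{eq:dyadic}, this gives
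\begin{equation}\label{eq:upper}
\sum_{l<2^i}\|\delta(L_{i,l})\|_2\le C2^{-i(a/2-1)}f(\sqrt n),\qquad\|\delta(W)\|_2\le Cf(\sqrt n).
\end{equation}
This is Young's argument, and it proves the inequality $\le$ in \eqref{eq:exponent}. Here we use that $G$ is not hyperbolic, so the right side of \eqref{eq:exponent} is at least $1$. If $\davg(n)=O(n^{\alpha/2})$ with $\alpha>1$, then Proposition~\ref{prop:tile} with $n_j=8b\,4^j$ gives $\delta(n)=O(n^\alpha)$. This proves the inequality $\ge$.

Suppose that $\delta\asymp f$. Given a large $n$, let $J$ be maximal with $8b\,4^J\le n$. Fix an integer $m$, and apply Proposition~\ref{prop:tile} with $n_j=n$ for $j\ge J-m$ and $n_j=8b\,4^j$ for $j<J-m$. Bounding the terms with $j<J-m$ by \eqref{eq:upper}, we get
$$cf(2^J)\le C2^J+C2^{-m(a-1)}f(2^J)+C_m\davg(n),$$
where only $C_m$ depends on $m$. For a large fixed $m$ and all large $n$, the first two terms on the right add up to at most half of the left side. So $\davg(n)\ge c'f(\sqrt n)$, and $\davg(n)\asymp f(\sqrt n)$ by \eqref{eq:upper}. The bound in probability follows from Markov's inequality and Proposition~\ref{prop:small}.

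Finally, suppose that $\davg(n)\asymp f(\sqrt n)$. Proposition~\ref{prop:tile} with $n_j=8b\,4^j$ gives $\delta=O(f)$, so \eqref{eq:upper} holds. Take expectations in \eqref{eq:dyadic}. The levels $i\ge m$ contribute at most $C2^{-m(a/2-1)}f(\sqrt n)$. Since $\pp_n[L_{i,l}>m\sqrt n]\le C/m^2$, the triangles with $L_{i,l}>m\sqrt n$ contribute at most $Cf(\sqrt n)/m$, by Cauchy--Schwarz. The remaining triangles contribute at most $2^m\delta(m\sqrt n)$. For a large fixed $m$ we obtain $\delta(m\sqrt n)\ge cf(\sqrt n)$, and hence $\delta\asymp f$.
\end{proof}

\subsection{Tiling a loop by random loops}

\begin{proof}[Proof of Proposition \ref{prop:tile}]
Take an integer $b\ge\max\{2,12C_0\}$. Let $w$ be a null word, padded with $1$'s to have length $2^J$, and let $x_i$, $i\in\Z/2^J\Z$, be its vertices. For $0\le j<J$ and $i\in\Z/2^{J-j}\Z$, choose $y_{j,i}$ uniformly in the ball of radius $2^j$ around $x_{i2^j}$, all independently.

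Let $h_0=b$. For $j\le J-2$, let $h_{j+1}\in\{b4^{j+1}-1,\,b4^{j+1}\}$ have the parity of $n_j$, and let
$$v_j=(n_j-h_{j+1})/2-h_j\ge b4^j.$$
Given the points $y_{j,i}$, choose the following bridges independently:
\begin{itemize}
\item $\alpha_{j,i}$, of length $h_j$, from $y_{j,i}$ to $y_{j,i+1}$;
\item $\beta_{j,i}$, of length $v_j$, from $y_{j+1,i}$ to $y_{j,2i}$, for $j\le J-2$;
\item $\gamma$, of length $n_{J-1}-h_{J-1}$, from $y_{J-1,0}$ to $y_{J-1,1}$.
\end{itemize}
Join each $x_i$ to $y_{0,i}$ by a letter. This tiles $w$ by three kinds of polygons. Along $w$ there are $2^J$ quadrilaterals of length $b+3$, with total area at most $C2^J$. For each $j\le J-2$ there are $2^{J-j-1}$ pentagons of level $j$,
$$\beta_{j,i}\,\alpha_{j,2i}\,\alpha_{j,2i+1}\,\beta_{j,i+1}^{-1}\,\alpha_{j+1,i}^{-1},$$
each of length $n_j$. In the middle there are two bigons of level $J-1$, namely $\alpha_{J-1,0}\gamma^{-1}$ and $\gamma\alpha_{J-1,1}$, each of length $n_{J-1}$.

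A side of a polygon of level $j$ has length $t\ge b4^j/2$, and its endpoints $y,y'$ satisfy $d(y,y')\le6\cdot2^j\le t/C_0$. By Theorem~\ref{thm:hsc}, $p_t(y^{-1}y')\ge ct^{-D/2}$. In particular, all the bridges are defined.

Let $u$ be a null word of length $n_j$. If a given pentagon of level $j$ reads $u$, then its first corner determines the other four. The corners are independent, so these four are in the right places with probability at most $C2^{-4jD}$. Given the corners, the five bridges spell $u$ with probability at most
$$C\mu(u)\,(h_j^2h_{j+1}v_j^2)^{D/2}\le C\mu(u)\,2^{3jD}n_j^{D}.$$
On the other hand, $\pp_{n_j}[W=u]=\mu(u)/p_{n_j}(1)\ge c\mu(u)n_j^{D/2}$. So the pentagon reads $u$ with probability at most
$$C(n_j/4^j)^{D/2}\,\pp_{n_j}[W=u],$$
and its expected area is at most $C(n_j/4^j)^{D/2}\davg(n_j)$. In the same way, with $j=J-1$, a bigon reads $u$ with probability at most
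$$C2^{-jD}\mu(u)(h_jn_j)^{D/2}\le C\,\pp_{n_j}[W=u].$$
Since $\delta(w)$ is at most the expected total area of the polygons, the proposition follows.
\end{proof}

\subsection{Loops with small area}

\begin{proof}[Proof of Proposition \ref{prop:small}]
By the Paley--Zygmund and Markov inequalities, there is an integer $K$ such that for all large $m$,
\begin{equation}\label{eq:pz}
\pp_{2m}\bigl[K^{-1}\le\delta(W)/f(\sqrt m)\le K\bigr]\ge1/K.
\end{equation}
Fix $J$, let $n$ be large, and let $m_i=\lfloor n/(3K^2)^i\rfloor$ for $1\le i\le J$. Then $\sum m_i\le n/2$ and $f(\sqrt{m_{i+1}})\le f(\sqrt{m_i})/3K^2$. Let $u_1,\dots,u_J$ be consecutive subwords at the start of the walk, of lengths $m_1,\dots,m_J$. Given the walk, let $u_1',\dots,u_J'$ be independent bridges with the same lengths and endpoints. Call $i$ \emph{good} if
$$K^{-1}\le\delta(u_i'u_i^{-1})/f(\sqrt{m_i})\le K,$$
and let $g$ be the number of good indices.

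Exchanging $u_i$ and $u_i'$ preserves the joint law under $\pp_n$ and the set of good indices. Consider the $2^g$ loops obtained from $W$ by exchanges at good indices. If $W'$ and $W''$ come from different sets of exchanges, then $W'(W'')^{-1}$ is a product of conjugates of the words $(u_i'u_i^{-1})^{\pm1}$, one for each index where the sets differ. The areas of these words decrease by a factor of at least $3$ from one good index to the next. By \eqref{eq:norm},
$$\delta(W')+\delta(W'')\ge f(\sqrt{m_J})/2K.$$
So at most one of the $2^g$ loops has area less than $f(\sqrt{m_J})/4K$. By \eqref{eq:density},
$$\pp_n\bigl[\delta(W)<f(\sqrt{m_J})/4K\bigr]\le\E_n[2^{-g}]\le C\,\E[2^{-g}].$$

Under $\pp$, the pairs $(u_i,u_i')$ are independent. If $u,u'$ have length $m_i$ and $\bar u=\bar u'$, then by \eqref{eq:density},
$$\pp[(u_i,u_i')=(u,u')]=\frac{\mu(u)\mu(u')}{p_{m_i}(\bar u)}\ge c\,\pp_{2m_i}[W=u'u^{-1}].$$
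By \eqref{eq:pz}, each index is good with probability at least $c/K$, so $\E[2^{-g}]\le(1-c/2K)^J$. Since $f(\sqrt{m_J})\asymp f(\sqrt n)$ for fixed $J$, it suffices to take $J$ large.
\end{proof}

\section{Proof of Theorem \ref{thm:amen}}\label{sec:amen}

We may assume that $M>0$ and $\epsilon<1$. Let $A=M/4\ell$. In this section, constants depend only on $k$ and $\mu$.

\subsection{Sketch of proof}

Give each fibre $F_x=\{u\in F\mid\bar u=x\}$ the metric
$$\varrho(u,v)=\delta(u^{-1}v).$$
By \eqref{eq:norm}, right multiplication by $s\in S$ is an isometry from $F_x$ to $F_{x\bar s}$. Let $\nu_{t,x}$ be the law of $W_t\in F_x$ given $X_t=x$. If $p_t(x)=0$, let it be any point mass in $F_x$.

If $W$ has small area with substantial probability, then for many $x$, a substantial part of $\nu_{t,x}$ lies in a small ball. There may be several such balls, with no consistent way of choosing one. We will show that, for a suitable $j\le k$, the list of the $j$ best balls can be chosen consistently at neighboring points. Transport around $w_i$ then takes the list to itself. Two of the $k+1$ words must take a given ball to the same place, and this produces a small filling of $w_i^{-1}w_{i'}$.

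For $Z\subset F_x$, let $U(Z)$ be the union of the open balls of radius $A$ centered at the points of $Z$. For $j\ge0$, let
$$q_t^j(x)=\max\{\nu_{t,x}(U(Z))\mid Z\subset F_x,\ \#Z\le j\}.$$
The maximum is attained, since $\nu_{t,x}$ has finite support. Let $Z_t^j(x)$ attain it; this set is non-empty when $j\ge1$. The next lemma says that nearly optimal sets are close to each other wherever $j\mapsto q_t^j(x)$ is strictly concave.

\begin{lem}\label{lem:stable}
Let $Z,Z'\subset F_x$ have at most $j$ points, and suppose that
$$\nu_{t,x}(U(Z))+\nu_{t,x}(U(Z'))>q_t^{j-1}(x)+q_t^{j+1}(x).$$
Then $\varrho(z,Z')<2A$ for all $z\in Z$.
\end{lem}
\begin{proof}
Otherwise $U(\{z\})$ is disjoint from $U(Z')$ for some $z\in Z$. Moving $z$ from $Z$ to $Z'$ then does not decrease the left side. But the new sets have at most $j-1$ and $j+1$ points.
\end{proof}

\subsection{Estimates for a single step}

For $0\le t<n$, $x\in G$ and $s\in S$, define
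$$\Delta_t(x,s)=\sum_{j=1}^{k+1}\Bigl(q_t^j(x)-\nu_{t,x}\bigl(U(Z_{t+1}^j(x\bar s)s^{-1})\bigr)\Bigr)+\sum_{j=1}^{k+1}\bigl|q_t^j(x)-q_{t+1}^j(x\bar s)\bigr|.$$
Each of the $2(k+1)$ terms lies in $[0,1]$.

\begin{lem}\label{lem:mart}
We have $\sum_{t<n}\E_n[\Delta_t(X_t,s_{t+1})]\le2(k+1)\sqrt n$. Moreover, for all $t\le n$,
$$\E_n[q_t^1(X_t)]\ge\pp_n[\delta(W)<A].$$
\end{lem}
\begin{proof}
Fix $j$, and let
$$\xi_t=q_t^j(X_t),\qquad\xi_t'=\nu_{t,X_t}\bigl(U(Z_{t+1}^j(X_{t+1})s_{t+1}^{-1})\bigr)\le\xi_t.$$
Under $\pp_n$, the law of $W_t$ given $X_t$ and $s_{t+1}$ is $\nu_{t,X_t}$. So $\xi_t'$ is the conditional probability, given $X_t$ and $s_{t+1}$, that $W_{t+1}\in U(Z_{t+1}^j(X_{t+1}))$. It follows that
$$\E_n[\xi_t'\mid X_{t+1}]=\xi_{t+1}.$$
Hence $\sum_t\E_n[\xi_t-\xi_t']=\E_n[\xi_0-\xi_n]\le1$. Also $\E_n[\xi_t\xi_{t+1}]\ge\E_n[\xi_{t+1}^2]$, so
$$\sum_t\E_n[(\xi_t-\xi_{t+1})^2]\le\sum_t\E_n[\xi_t^2-\xi_{t+1}^2]\le1.$$
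By Cauchy--Schwarz, $\sum_t\E_n|\xi_t-\xi_{t+1}|\le\sqrt n$. Summing over $j$ gives the first claim. For the second, take $j=1$. Then $\E_n[\xi_t]$ is non-increasing in $t$, and $\xi_n\ge\nu_{n,1}(U(\{1\}))=\pp_n[\delta(W)<A]$.
\end{proof}

We also need the law of $X_t$ to be almost invariant. We obtain this from entropy, as is usual for unconditioned walks \cite{KV,EK}. Let $\pi_t(x)=\pp_n[X_t=x]$ and $\pi_t(x,s)=\pp_n[X_t=x,\ s_{t+1}=s]$, and set
$$\eta_t=\sum_{x,s}|\pi_t(x,s)-\pi_t(x)\mu(s)|+\sum_{x,s}|\pi_t(x,s)-\pi_{t+1}(x\bar s)\mu(s)|.$$

\begin{lem}\label{lem:entropy}
We have $\sum_{t<n}\eta_t\le2\sqrt{2n\Phi(n)}$.
\end{lem}
\begin{proof}
Note that
$$\pi_t(x)=\frac{p_t(x)p_{n-t}(x)}{p_n(1)},\qquad\pi_t(x,s)=\frac{p_t(x)\mu(s)p_{n-t-1}(x\bar s)}{p_n(1)}.$$
So the relative entropies of $\pi_t(x,s)$ with respect to the probability measures $\pi_t(x)\mu(s)$ and $\pi_{t+1}(x\bar s)\mu(s)$ on $G\times S$ are
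$$\E_n\Bigl[\ln\frac{p_{n-t-1}(X_{t+1})}{p_{n-t}(X_t)}\Bigr]\quad\text{and}\quad\E_n\Bigl[\ln\frac{p_t(X_t)}{p_{t+1}(X_{t+1})}\Bigr].$$
Each of these sums over $t$ to $-\ln p_n(1)\le\Phi(n)$. The lemma follows from Pinsker's inequality and Cauchy--Schwarz.
\end{proof}

\subsection{Transport around a loop}

\begin{proof}[Proof of Theorem \ref{thm:amen}]
By Lemmas~\ref{lem:mart} and \ref{lem:entropy}, we can fix a time $t<n$ with
$$\eta_t+\E_n[\Delta_t(X_t,s_{t+1})]\le C\sqrt{\Phi(n)/n}.$$
Define
$$E(x)=\sum_{s\in S}\Bigl(|\pi_t(x)-\pi_t(x\bar s)|+\pi_t(x)\Delta_t(x,s)\Bigr).$$
For every $s\in S$, we have $\sum_x|\pi_t(x)-\pi_{t+1}(x\bar s)|\le\eta_t/\mu(s)$. Using this for $s$ and for $1$ gives $\sum_x|\pi_t(x)-\pi_t(x\bar s)|\le C\eta_t$. Furthermore,
$$\sum_{x,s}\pi_t(x)\mu(s)\Delta_t(x,s)\le\E_n[\Delta_t(X_t,s_{t+1})]+2(k+1)\eta_t.$$
Thus $\sum_xE(x)\le C\sqrt{\Phi(n)/n}$.

Let $V\subset G$ be the set of vertices of the loops $w_0,\dots,w_k$, so that $\#V\le(k+1)\ell$. Let $\kappa=\epsilon/30k$. If the constant $c$ in the theorem is small enough, then
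$$\sum_{x\in G}\sum_{v\in V}E(xv)\le\kappa\epsilon/2.$$
Suppose that $\pp_n[\delta(W)<A]>1/(k+1)+\epsilon$. By Lemma~\ref{lem:mart}, the set where $q_t^1\ge1/(k+1)+\epsilon/2$ has $\pi_t$-measure at least $\epsilon/2$. So there is an $x$ with $\pi_t(x)>0$ and
\begin{equation}\label{eq:goodx}
q_t^1(x)\ge\frac1{k+1}+\frac\epsilon2,\qquad\sum_{y\in xV}E(y)\le\kappa\pi_t(x).
\end{equation}

Each $y\in xV$ is joined to $x$ by a path in $xV$ with no repeated vertex. Summing along this path gives $\pi_t(y)\ge(1-\kappa)\pi_t(x)\ge\pi_t(x)/2$. So by \eqref{eq:goodx},
\begin{equation}\label{eq:defect}
\sum_{y\in xV}\sum_{s\in S}\Delta_t(y,s)\le2\kappa.
\end{equation}
For $j\le k+1$, we have $|q_t^j(y)-q_t^j(y\bar s)|\le\Delta_t(y,s)+\Delta_t(y\bar s,1)$. When we sum this along the same path, no term of \eqref{eq:defect} is used twice. Hence
\begin{equation}\label{eq:const}
|q_t^j(y)-q_t^j(x)|\le2\kappa\quad\text{for all }y\in xV\text{ and }0\le j\le k+1.
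\end{equation}

The increments $q_t^j(x)-q_t^{j-1}(x)$, $1\le j\le k+1$, have sum at most $1$, so one of them is at most $1/(k+1)$. By \eqref{eq:goodx}, the first exceeds this by at least $\epsilon/2$. So for some $1\le j\le k$, the $j$th increment exceeds the next by at least $\epsilon/2k=15\kappa$. Fix this $j$. By \eqref{eq:const},
$$2q_t^j(y)-q_t^{j-1}(y)-q_t^{j+1}(y)\ge7\kappa\quad\text{for all }y\in xV.$$
Write $Z(y)=Z_{t+1}^j(y)$, and let $y\in xV$ and $s\in S$. By \eqref{eq:defect}, both $U(Z(y))$ and $U(Z(y\bar s)s^{-1})$ have $\nu_{t,y}$-measure at least $q_t^j(y)-2\kappa$. Lemma~\ref{lem:stable} therefore applies, and gives
$$\varrho(zs,Z(y\bar s))<2A\quad\text{for all }z\in Z(y).$$

Fix $z\in Z(x)$ and apply this to the letters of $w_i$ in turn. Since right multiplication is an isometry, we get $\varrho(zw_i,Z(x))<2A\ell$ for $0\le i\le k$. The set $Z(x)$ has at most $k$ points, so there are $i\ne i'$ with
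$$\delta(w_i^{-1}w_{i'})=\varrho(zw_i,zw_{i'})<4A\ell=M.$$
This contradicts the hypothesis.
\end{proof}

\section{Application to polycyclic groups}\label{sec:poly}

The lower bound in Theorem~\ref{thm:poly} will come from Theorem~\ref{thm:amen}. For the upper bound, it is not enough to control the diameter of the loop, which is of order at least $\sqrt n$ in a product such as $\mathrm{Sol}\times\Z$. We will only control how far the loop travels in the directions that cause exponential distortion.

We recall the structure of a polycyclic group $G$ (see \cite{Se}). It has normal subgroups $N\le G_0$ such that $N$ is finitely generated, torsion-free and nilpotent, $G_0$ has finite index, and $G_0/N\cong\Z^r$. Fix a set $T\ni1$ of coset representatives for $G_0$. The group $G/N$ acts properly and cocompactly by isometries on $\R^r$, with $G_0/N$ acting by translations.

Conjugation gives an action $\Ad$ of $G$ on the Lie algebra $\mathfrak n$ of the Mal'cev completion of $N$, with $\det\Ad=\pm1$. The factors $N_i/N_{i-1}$ of the upper central series of $N$ are free abelian, and $G_0$ acts on them through the abelian group $G_0/N$. So $\Ad(G_0)$ is triangular in some basis of $\mathfrak n\otimes\C$. Its diagonal entries are characters $\chi:G_0/N\to\C^*$. Each has an eigenvector in the complex dual of one of the factors, which gives a non-zero homomorphism $\psi:N_i\to\C$ with
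\begin{equation}\label{eq:weight}
\psi(gug^{-1})=\chi(g)\psi(u)\quad\text{for all }g\in G_0,\ u\in N_i.
\end{equation}
Let $l_\chi$ be the linear form on $\R^r$ with $l_\chi(g\cdot0)=\ln|\chi(g)|$ for $g\in G_0$. The \emph{height} of $g\in G$ is
$$h(g)=\max_\chi|l_\chi(g\cdot0)|.$$
For $BS(1,q)=\Z[1/q]\rtimes\Z$, we use the same notation, with $G_0=G$, $N=N_1=\Z[1/q]$, $\chi(x,j)=q^j$, and $\psi$ the inclusion into $\C$.

\begin{lem}\label{lem:height}
For all $n$ and $R$, $\ \pp[X_n=1,\ \max_{t\le n}h(X_t)\ge R]\le Ce^{-cR}$.
\end{lem}

\begin{lem}\label{lem:fill}
If $w$ is a null word of length $n\ge1$ whose vertices have height at most $R$, then $\delta(w)\le(Cne^R)^C$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
By Theorem~\ref{thm:alex} and Lemma~\ref{lem:height}, $\pp_n[\max_th(X_t)\ge Cn^{1/3}]\to0$ if $C$ is large enough. The upper bound then follows from Lemma~\ref{lem:fill}.

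For the lower bound, take $k\ge4/\epsilon$ and apply Theorem~\ref{thm:amen} with $\epsilon/4$ in place of $\epsilon$. By Theorem~\ref{thm:alex}, we can take $\ell=c'n^{1/3}$ for some $c'>0$. The Dehn function is exponential (for $BS(1,q)$, see \cite{Bri}), so there is a $K\ge1$ with $e^{m/K}\le\delta(m)\le e^{Km}$ for large $m$. Let $\ell_i=\ell/(2K^2)^i$, and let $w_i$ be a null word of length at most $\ell_i$ and area $\delta(\ell_i)$. For large $n$, we have $\delta(\ell_{i+1})\le\delta(\ell_i)^{1/2}$. So for $0\le i<j\le k$,
$$\delta(w_i^{-1}w_j)\ge\delta(\ell_i)-\delta(\ell_j)\ge\tfrac12e^{\ell_k/K}.$$
Thus $\delta(W)\ge e^{\ell_k/K}/8\ell$ with probability at least $1-\epsilon/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:height}]
It suffices to treat one character $\chi$. Write $H(g)=l_\chi(g\cdot0)$; this is a Lipschitz function which depends only on $gN$. Let $\psi:N_i\to\C$ be as in \eqref{eq:weight}. The maps $u\mapsto\psi(\tau u\tau^{-1})$, $\tau\in T$, are finitely many non-zero homomorphisms to $\C$, so some $u\in N_i$ lies in none of their kernels. By \eqref{eq:weight},
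\begin{equation}\label{eq:digit}
C^{-1}e^{H(g)}\le|\psi(gug^{-1})|\le Ce^{H(g)}\quad\text{for all }g\in G.
\end{equation}

Let $\omega$ be a word representing $u$, let $b$ be its length, and let $\theta=\min\{\mu(\omega),\mu(1)^b\}$. We generate the walk in independent blocks of $b$ letters. A block is \emph{marked} with probability $2\theta$, and in that case a fair coin decides whether it is $\omega$ or $1^b$. An unmarked block is drawn from the remaining mass. Since $u\in N$, the sequence $H(X_{jb})$ does not depend on the coins. Its increments are bounded by some $C_1$.

Fix a large $L>C_1$, and let $\sigma_m$ be the first multiple of $b$ with $|H(X_{\sigma_m})|\ge mL$. These times are strictly increasing, and the values $H(X_{\sigma_m})$ differ pairwise by at least $L-C_1$. Let $J=\lfloor(R-C_1)/L\rfloor-1$, which we may assume is positive. If $|H(X_t)|\ge R$ for some $t\le n$, then $\sigma_{J+1}\le n$. On this event, let $B$ be the set of $m\le J$ for which the block starting at $\sigma_m$ is marked.

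Condition on everything except the coins $\zeta_m\in\{0,1\}$ of these blocks, and let $X^0$ be the walk obtained by making all of these blocks $1^b$. Then
$$X_n=\Bigl(\prod_{m\in B}X^0_{\sigma_m}u^{\zeta_m}(X^0_{\sigma_m})^{-1}\Bigr)X^0_n.$$
If $L$ is large enough, then by \eqref{eq:digit} the numbers $\psi(X^0_{\sigma_m}u(X^0_{\sigma_m})^{-1})$ have moduli which differ pairwise by factors of at least $3$. Their subset sums are therefore distinct, so at most one choice of the coins gives $X_n=1$. By the strong Markov property at the times $\sigma_m$,
$$\pp[X_n=1,\ \sigma_{J+1}\le n]\le\E\bigl[2^{-\#B}1_{\{\sigma_{J+1}\le n\}}\bigr]\le(1-\theta)^J.\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fill}]
In $BS(1,q)$, a vertex $(x,j)$ of $w$ has $q^{|j|}\le e^R$ and $|x|\le ne^R$, and the denominator of $x$ divides a power of $q$ which is at most $e^R$. Expanding $x$ in base $q$ shows that its word length is at most $C(R+\ln n+1)$. Joining each vertex to $1$ by a geodesic gives $\delta(w)\le n\,\delta(C(R+\ln n+1))$, as required.

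Now let $G$ be polycyclic, and let $x_0,\dots,x_n$ be the vertices of $w$. We first contract $w$ in $G/N$. For $0\le i,j\le n$, choose $y_{i,j}\in G/N$ with $y_{i,j}\cdot0$ at bounded distance from $\frac jn(x_i\cdot0)$. We take $y_{i,n}=x_iN$, and $y_{i,j}=1$ on the other three sides of the square. Neighboring elements of this grid are at bounded distance. Label the edges between them by words of bounded length, using the letters of $w$ on the top side and empty words on the other sides. Then $w$ is freely equal to a product of $n^2$ words $uvu^{-1}$, where $v$ has bounded length, $\bar v\in N$, and $u$ labels an initial part of a column. In particular, $u$ has length at most $Cn$, and its prefixes have height at most $R+C$.

We claim that if $g$ is represented by a prefix or a suffix of such a word $u$, then
\begin{equation}\label{eq:ad}
\|\Ad(g)\|\le(Cne^R)^C.
\end{equation}
Write the $m$th prefix as $g_m\tau_m$, with $g_m\in G_0$ and $\tau_m\in T$. The elements $g_{m-1}^{-1}g_m$ lie in a fixed finite set, so $\Ad(g_m)$ is a product of $m$ triangular matrices with bounded entries. An entry of this product is a sum of at most $(Cn)^{\dim\mathfrak n}$ terms. Each term is a product of at most $\dim\mathfrak n$ off-diagonal entries and at most $\dim\mathfrak n$ runs of diagonal entries. Each run has the form $\chi(g_{m'})^{-1}\chi(g_{m''})$, so its modulus is at most $Ce^{2R}$. This proves \eqref{eq:ad} for prefixes. Since $\det\Ad=\pm1$, it also holds for their inverses, and hence for suffixes.

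The group $N$ is a cocompact lattice in its Mal'cev completion, so an element $z\in N$ has word length at most $C(1+\|\log z\|)$ in $N$. By \eqref{eq:ad}, for each suffix $g$ of $u$, the element $g\bar vg^{-1}$ has length at most $\Lambda=(Cne^R)^C$ in $N$.

Enlarge the presentation of $G$ by a finite presentation of $N$ and by relations describing the action of $S$ on the generators of $N$. This decreases $\delta(w)$ by at most a constant factor. Let $\delta_N$ be the Dehn function of $N$. We rewrite $v$ in the generators of $N$ and conjugate by the letters of $u$ one at a time, shortening the result to a geodesic of $N$ after each step. This turns $uvu^{-1}$ into a word of length at most $\Lambda$ in $N$, at a cost of at most $Cn(\Lambda+\delta_N(C\Lambda))$. The product of the $n^2$ resulting words is null in $N$, so
$$\delta(w)\le Cn^3\bigl(\Lambda+\delta_N(C\Lambda)\bigr)+C\delta_N(n^2\Lambda).$$
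Since $\delta_N$ is polynomially bounded, this proves the lemma.
\end{proof}

\section{Extensions to other groups and other averages}\label{sec:ext}

Theorem~\ref{thm:gromov} has a quantitative form which only involves return probabilities.

\begin{prop}\label{prop:rd}
Suppose that $\delta(n)=O(n^\alpha)$, and let $\Psi_1(n)=\Psi(n)+\ln n$. If $\alpha>2$, then $\davg(n)=O\bigl((n\Psi_1(n))^{\alpha/2}\bigr)$. If $\alpha=2$, then $\davg(n)=O(n\Psi_1(n)\ln n)$.
\end{prop}
\begin{proof}
Use Proposition~\ref{prop:diam} with $\lambda=(\alpha+2)\ln n$. The exceptional event contributes $O(1)$ to $\davg(n)$. Outside it, $L_{i,l}^2\le C2^{-i}n\Psi_1(n)$ for all $i$ and $l$, and we apply \eqref{eq:dyadic}.
\end{proof}

A group has the \emph{rapid decay property} if convolution by any function $\phi$ supported in the ball of radius $r\ge1$ has norm at most $Cr^C\|\phi\|_2$ on $\ell^2(G)$. Taking $\phi=p_m$ gives $\rho^{2m}\le Cm^Cp_{2m}(1)$, so $\Psi(n)=O(\ln n)$. Thus \eqref{eq:young} holds in all such groups, up to a power of $\ln n$. For example, mapping class groups \cite{BM,Mo} and groups acting properly and cocompactly on CAT(0) cube complexes \cite{CR} have rapid decay and at most quadratic Dehn functions. They therefore satisfy
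$$\davg(n)=O\bigl(n(\ln n)^2\bigr).$$

When the Dehn function is exponential, the mean can be dominated by very rare loops. Consider $BS(1,q)=\langle a,t\mid tat^{-1}=a^q\rangle$, with $\mu$ uniform on the five letters of $S$. The word $[t^jat^{-j},a]$ has length $4j+4$, and its area is well known to be $2(1+q+\dots+q^{j-1})$. Each null word of length $n$ has $\pp_n$-probability at least $5^{-n}$, so $\davg(n)\ge5^{-n}q^{n/4-3}$ for $n\ge8$. For $q>625$, this is exponential. So the growth hypothesis in Theorem~\ref{thm:gromov} is needed, and Theorem~\ref{thm:poly} does not hold for the mean.

Theorem~\ref{thm:nil} also applies to Sapir's \emph{random Dehn function} \cite{BV,SY}. Given words $v_x$ representing $x^{-1}$, this is $\drnd(n)=\E[\delta(W_nv_{X_n})]$. Write a loop of length $2n$ as $u(u')^{-1}$, where $u$ and $u'$ have length $n$ and represent the same element $x$. Its area is at most $\delta(uv_x)+\delta(u'v_x)$. In a virtually nilpotent group, \eqref{eq:density} then gives $\davg(2n)\le C\drnd(n)$ for every choice of the $v_x$. If the $v_x$ are geodesics, the proof of \eqref{eq:upper} also bounds $\drnd$ from above. So for geodesic $v_x$ and regular $f$, $\delta\asymp f$ implies $\drnd(n)\asymp f(\sqrt n)$.

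For nilpotent groups whose Dehn function is quadratic or nearly so, Theorem~\ref{thm:nil} gives the exponent of $\davg$, but it does not address the logarithmic factors studied in \cite{SY}. We also do not know whether the bound $o(n^\alpha)$ in Theorem~\ref{thm:gromov} can always be improved by a power of $n$. By Proposition~\ref{prop:rd}, it can be whenever $\Psi(n)=O(n^\beta)$ for some $\beta<1$.

\begin{thebibliography}{GHR}

\bibitem[Al]{Al} G.~Alexopoulos, \emph{A lower estimate for central probabilities on polycyclic groups}, Canad. J. Math. \textbf{44} (1992).

\bibitem[BM]{BM} J.~Behrstock and Y.~Minsky, \emph{Centroids and the rapid decay property in mapping class groups}, J. London Math. Soc. \textbf{84} (2011).

\bibitem[BLR]{BLR} M.~Blum, M.~Luby and R.~Rubinfeld, \emph{Self-testing/correcting with applications to numerical problems}, J. Comput. System Sci. \textbf{47} (1993).

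\bibitem[BV]{BV} O.~Bogopolski and E.~Ventura, \emph{The mean Dehn functions of abelian groups}, J. Group Theory \textbf{11} (2008).

\bibitem[Bo]{Bo} B.~Bowditch, \emph{A short proof that a subquadratic isoperimetric inequality implies a linear one}, Michigan Math. J. \textbf{42} (1995).

\bibitem[Bri]{Bri} M.~Bridson, \emph{The geometry of the word problem}, Invitations to geometry and topology, Oxford Univ. Press, 2002.

\bibitem[Ca]{Ca} T.~K. Carne, \emph{A transmutation formula for Markov chains}, Bull. Sci. Math. \textbf{109} (1985).

\bibitem[CR]{CR} I.~Chatterji and K.~Ruane, \emph{Some geometric groups with rapid decay}, Geom. Funct. Anal. \textbf{15} (2005).

\bibitem[CT]{CT} Y.~Cornulier and R.~Tessera, \emph{Geometric presentations of Lie groups and their Dehn functions}, Publ. Math. IH\'ES \textbf{125} (2017).

\bibitem[EK]{EK} A.~Erschler and A.~Karlsson, \emph{Homomorphisms to $\R$ constructed from random walks}, Ann. Inst. Fourier \textbf{60} (2010).

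\bibitem[GG]{GG} J.~Garc\'{\i}a-Mej\'{\i}a and A.~Goldsborough, \emph{Random Dehn function of groups}, arXiv:2411.12715.

\bibitem[GHR]{GHR} S.~Gersten, D.~Holt and T.~Riley, \emph{Isoperimetric inequalities for nilpotent groups}, Geom. Funct. Anal. \textbf{13} (2003).

\bibitem[Gr]{Gr} M.~Gromov, \emph{Asymptotic invariants of infinite groups}, Geometric group theory, Vol.~2, London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem[HSC]{HSC} W.~Hebisch and L.~Saloff-Coste, \emph{Gaussian estimates for Markov chains and random walks on groups}, Ann. Probab. \textbf{21} (1993).

\bibitem[KV]{KV} V.~Kaimanovich and A.~Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. \textbf{11} (1983).

\bibitem[Ke]{Ke} H.~Kesten, \emph{Full Banach mean values on countable groups}, Math. Scand. \textbf{7} (1959).

\bibitem[KR]{KR} E.~Kukina and V.~Roman'kov, \emph{Subquadratic growth of the averaged Dehn function for free abelian groups}, Siberian Math. J. \textbf{44} (2003).

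\bibitem[LPT]{LPT} C.~Llosa Isenrich, G.~Pallier and R.~Tessera, \emph{Cone-equivalent nilpotent groups with different Dehn functions}, Proc. London Math. Soc. \textbf{126} (2023).

\bibitem[Mo]{Mo} L.~Mosher, \emph{Mapping class groups are automatic}, Ann. of Math. \textbf{142} (1995).

\bibitem[PSC]{PSC} C.~Pittet and L.~Saloff-Coste, \emph{Random walks on finite rank solvable groups}, J. Eur. Math. Soc. \textbf{5} (2003).

\bibitem[Ro]{Ro} V.~Roman'kov, \emph{Asymptotic growth of averaged Dehn functions for nilpotent groups}, Algebra and Logic \textbf{46} (2007).

\bibitem[SY]{SY} B.~Schapira and R.~Young, \emph{Windings of planar random walks and averaged Dehn function}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{47} (2011).

\bibitem[Se]{Se} D.~Segal, \emph{Polycyclic groups}, Cambridge Univ. Press, 1983.

\bibitem[We]{We} S.~Wenger, \emph{Nilpotent groups without exactly polynomial Dehn function}, J. Topol. \textbf{4} (2011).

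\bibitem[Yo]{Yo} R.~Young, \emph{Averaged Dehn functions for nilpotent groups}, Topology \textbf{47} (2008).

\end{thebibliography}

\end{document}
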